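\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[in, headings]{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pps}[thm]{Proposition}
\newtheorem{csq}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\newcommand{\nv}{\nabla_{\mathbb V}}
\newcommand{\nh}{\nabla_{\mathbb H}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\frk}[1]{\mathfrak{#1}}

\title[Frame flow ergodicity without pinching]{Frame flow ergodicity without pinching for magnetic flows and conformal deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D30, 37D40, 53C15}
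\keywords{Magnetic frame flow, Frame flow ergodicity, Brin's conjecture, Pestov identity}

\begin{document}

\begin{abstract}
We prove two ergodicity theorems for frame flows which hold in every dimension and require no pinching. First, on a closed negatively curved manifold, every nonzero exact magnetic field has an ergodic magnetic frame flow at all sufficiently high energies. More precisely, there are only finitely many exceptions above any energy at which the magnetic curvature is negative. The same holds for every closed field that is non-resonant at one point. Second, for every nonconstant function $\phi$, the Riemannian frame flow of $e^{2\lambda\phi}g$ is ergodic for all but a discrete set of $\lambda$ in the range of negative curvature.

The proofs use a uniform bound on the Fourier degree of invariant tensors. This bound lets us continue them analytically to arbitrarily strong fields, where the dynamics is explicit.
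\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Throughout, $(M,g)$ is a smooth, closed, connected, oriented Riemannian manifold of dimension $n\geq 3$. We write $SM$ for its unit tangent bundle and $FM$ for its bundle of oriented orthonormal frames. In negative curvature the geodesic flow is ergodic, but its lift to $FM$ by parallel transport need not be, as K\"ahler metrics show. Brin conjectured that this \emph{frame flow} is ergodic whenever the holonomy group is $\SO(n)$ \cite[Conjecture 2.9]{Bri82}. The following is known.
\begin{itemize}
\item The frame flow is ergodic if $n\neq 7$ is odd, by Brin and Gromov \cite{BG80}.
\item It is ergodic for an open and dense set of negatively curved metrics \cite[Section 5]{Bri82}.
\item It is ergodic if $g$ is strictly $1/4$-pinched. This recent theorem of Zhang and Zhang \cite{ZZ26} builds on work of Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS24}.
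\end{itemize}
Without pinching, the conjecture is open in even dimensions and in dimension $7$.

Beaufort \cite{Bea26} introduced the magnetic version of this problem. Let $\Omega$ be a closed $2$-form, identified with a skew-symmetric endomorphism by $\Omega(a,b)=\langle\Omega a,b\rangle$. Put $(a\wedge b)c=\langle a,c\rangle b-\langle b,c\rangle a$. The \emph{magnetic frame flow} $\Phi^\Omega_t$ moves a frame with first vector $v$ by
\begin{equation}\label{eq:frame}
\dot x=v,\qquad \nabla_t w=\tfrac12(\Omega+v\wedge\Omega v)w\quad\text{for each vector $w$ of the frame}.
\end{equation}
It lifts the magnetic flow $\nabla_tv=\Omega v$ and preserves the natural volume of $FM$. Motion at speed $r$ in the field $\Omega$ is a rescaling of motion at unit speed in the field $\Omega/r$. The energy levels are thus described by the family $\Phi^{\lambda\Omega}$, high energy corresponding to small $\lambda$.

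The relevant curvature is the magnetic sectional curvature $\mathcal M^\Omega$ of Assenza \cite{Ass24}. For $v\in SM$ and $z\perp v$,
\begin{equation}\label{eq:curv}
\langle\mathcal M^\Omega_vz,z\rangle=\langle R(z,v)v,z\rangle-\langle(\nabla_z\Omega)v,z\rangle+\tfrac34\langle\Omega v,z\rangle^2+\tfrac14|\Omega z|^2 .
\end{equation}
If $g$ is negatively curved, then $\mathcal M^{\lambda\Omega}<0$ for small $\lambda$.

It is shown in \cite[Theorem 1.2]{Bea26} that $\Phi^\Omega$ is ergodic if $\Omega$ is small and $g$ is $\delta$-pinched, with a threshold that tends to $1$ along even dimensions. Stable ergodicity \cite{BP03} also gives results for small fields. Both approaches start from a metric whose own frame flow is ergodic.

\subsection{Magnetic frame flow ergodicity}

We show that the field itself produces ergodicity, whatever the behavior of the Riemannian frame flow.

\begin{thm}\label{thm:exact}
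Let $\Omega\not\equiv0$ be an exact $2$-form with $\mathcal M^\Omega<0$. Then $\Phi^{\lambda\Omega}$ is ergodic for all but finitely many $\lambda\in[-1,1]$.

In particular, if $g$ is any negatively curved metric and $\Omega\not\equiv0$ is any exact $2$-form, the magnetic frame flow is ergodic at all sufficiently high energies.
\end{thm}

This applies for instance to complex, quaternionic and Cayley hyperbolic manifolds, where $\lambda=0$ is an exception. Exactness only serves to exclude a rigid algebraic condition.

\begin{df}
A skew-symmetric endomorphism $A$ is \emph{resonant} if $A=0$, or if $A$ is invertible and $e^{TA}=\id$ for some $T>0$. A $2$-form $\Omega$ is \emph{resonant} if $\Omega_x$ is resonant for every $x\in M$.
\end{df}

\begin{thm}\label{thm:closed}
Let $\Omega$ be a closed $2$-form with $\mathcal M^\Omega<0$. Exactly one of the following holds.
\begin{itemize}
\item[(1)] The flow $\Phi^{\lambda\Omega}$ is ergodic for all but finitely many $\lambda\in[-1,1]$.
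\item[(2)] The flow $\Phi^{\lambda\Omega}$ is ergodic for no $\lambda\in[-1,1]$, and $\Omega$ is resonant.
\end{itemize}
\end{thm}

Thus (1) holds as soon as $\Omega$ is nonzero and degenerate at one point, or has two incommensurable eigenvalues at one point. This covers every nonzero closed field in dimension $7$. Alternative (1) also holds for every closed field if the Riemannian frame flow is ergodic.

\begin{rmq}\label{rmq:kahler}
Alternative (2) occurs. If $(M,g,J)$ is K\"ahler and $\Omega=cJ$, then $w=Jv$ solves \eqref{eq:frame}, both sides being equal to $-cv$. Such flows are therefore never ergodic, and the criterion \cite[Theorem 1.3]{Bea26} can only hold vacuously.
\end{rmq}

\subsection{Conformal deformations}

The same method gives a purely Riemannian result, with no excluded direction.

\begin{thm}\label{thm:conformal}
Let $\phi\in\mathcal C^\infty(M)$ be nonconstant, and let $I$ be a compact interval such that $g_\lambda=e^{2\lambda\phi}g$ is negatively curved for all $\lambda\in I$. Then the frame flow of $g_\lambda$ is ergodic for all but finitely many $\lambda\in I$.
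\end{thm}

Brin's genericity theorem provides some perturbation that restores ergodicity. Here the direction of the perturbation is arbitrary and prescribed in advance. In particular, a counterexample to Brin's conjecture would be isolated on every line of its conformal class.

\subsection{Method of proof}

The approach of \cite{CLMS24} turns non-ergodicity into an invariant tensor field that is polynomial in $v$. In \cite{CLMS24,ZZ26} this tensor is then ruled out by a Pestov identity, whose sign requires pinching. We use the Pestov identity only to bound the degree, and proceed in three steps.

First, we show that invariant tensors of $\Phi^{\lambda\Omega}$ have degree bounded uniformly in $\lambda$. Finiteness of the degree is due to Guillarmou, Paternain, Salo and Uhlmann \cite{GPSU16} when $\Omega=0$, and was left open for magnetic flows in \cite[Section 5.3]{Bea26}. Our proof uses weights on the frequency side, an idea of Paternain and Salo \cite{PS23}. As a by-product, it removes the extra curvature term from the tensor tomography theorem of \cite{Bea26} (Corollary \ref{cor:tomo}).

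Second, invariant tensors of bounded degree solve an elliptic system on $M$ that is affine in $\lambda$. If they exist for infinitely many $\lambda$, then they exist for all real $\lambda$, far outside the hyperbolic range. A related principle for polynomial first integrals on the $2$-torus appears in \cite{AV19}.

Third, we let $\lambda\to\infty$ and rescale around a point. This gives a polynomial invariant structure for a constant field on $\R^n$, which we exclude by solving the equations of motion.

\subsection{Perspectives}

Our results do not settle Brin's conjecture, since $\lambda=0$ may be among the exceptions, and we have no bound on the number of exceptions. We expect that under $\mathcal M^\Omega<0$, a nonzero closed field has a non-ergodic frame flow only in the situation of Remark \ref{rmq:kahler}. Proving this would require both treating the resonant fields and removing the exceptional energies.

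\subsection{Organization of the paper}

Section \ref{sec:prelim} relates ergodicity to invariant tensors. The three steps above occupy Sections \ref{sec:freq}, \ref{sec:cont} and \ref{sec:const}. The main theorems are deduced in Section \ref{sec:proofs}.

\section{Frame flows and invariant tensors}\label{sec:prelim}

\subsection{Two families of flows}

We treat both problems together. For $\lambda\in\R$, let $\Phi^\lambda$ be the flow on $FM$ given by
\begin{equation}\label{eq:family}
\dot x=v,\qquad\nabla_tw=\lambda\,\Theta(x,v)w,
\end{equation}
where $\Theta$ and a compact interval $I$ are chosen in one of two ways.

In the \emph{magnetic case}, $\Theta=\frac12(\Omega+v\wedge\Omega v)$ with $\Omega$ closed and $\mathcal M^\Omega<0$, and $I=[-1,1]$. By \eqref{eq:curv}, $\langle\mathcal M^{\lambda\Omega}_vz,z\rangle$ is convex in $\lambda$ and unchanged under $(\lambda,v)\mapsto(-\lambda,-v)$. Hence $\mathcal M^{\lambda\Omega}\leq-\kappa$ for some $\kappa>0$ and all $\lambda\in I$. By \cite[Proposition A.1]{AMT25}, the magnetic flow of $\lambda\Omega$ is Anosov for $\lambda\in I$. It preserves the Liouville measure.

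In the \emph{conformal case}, $\Theta=v\wedge\nabla\phi$ and $I$ is as in Theorem \ref{thm:conformal}. We may assume that $I$ is not a point. The Levi-Civita connection of $g_\lambda$ is
\[
\nabla_vw+\lambda\big(d\phi(v)w+d\phi(w)v-\langle v,w\rangle\nabla\phi\big).
\]
Multiplication of frames by $e^{-\lambda\phi}$ therefore conjugates $\Phi^\lambda$ to a time change of the frame flow of $g_\lambda$. In this case ``$\Phi^\lambda$ is ergodic'' refers to the latter flow.

Let $\mathcal N\to SM$ be the normal bundle, $\mathcal N_v=v^\perp$. Equation \eqref{eq:family} transports its tensor powers along orbits. A smooth section $u$ of $\mathcal N^{\otimes p}$ is invariant under this transport if and only if
\begin{equation}\label{eq:D}
D_\lambda u:=Xu+\lambda\big((\Theta v)^\vee u-\Theta\cdot u\big)=0 .
\end{equation}
Here $X$ is the geodesic vector field, $(\cdot)^\vee$ is the vertical lift, derivatives are taken with the pullback of the Levi-Civita connection, and $\Theta$ acts on tensors as a derivation.

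\subsection{The transitivity group}

Let $G=\SO(n-1)$, the structure group of $FM\to SM$. We use the following results of Brin \cite{Bri75}, in the form given in \cite[Sections 1 and 2.2]{Lef23}. They hold for any principal extension of a volume-preserving Anosov flow.

\begin{thm}\label{thm:brin}
For $\lambda\in I$ there is a closed subgroup $H_\lambda\subset G$ with the following properties.
\begin{itemize}
\item The flow $\Phi^\lambda$ is ergodic if and only if $H_\lambda=G$.
\item For every orthogonal representation $W$ of $G$, the smooth invariant sections of $FM\times_GW$ are in linear bijection with the vectors of $W$ fixed by $H_\lambda$.
\item The structure group of $FM\to SM$ reduces to $H_\lambda$.
\end{itemize}
\end{thm}

If $n\neq7$ is odd, the structure group of $TS^{n-1}$ has no proper reduction, so $H_\lambda=G$ for all $\lambda\in I$ \cite{BG80}. \emph{Except in Section \ref{sec:freq}, we assume from now on that $n$ is even or $n=7$.} Then the Lie algebra of $G$ is simple.

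Let $W_p\subset(\R^{n-1})^{\otimes p}$ be the orthogonal complement of the $G$-fixed tensors.

\begin{lem}\label{lem:group}
There is $p_0=p_0(n)$ such that every proper closed subgroup $H\subset G$ fixes a nonzero vector of $W_p$ for some $p\leq p_0$.
\end{lem}

\begin{proof}
It suffices to find a tensor of bounded order fixed by $H$ and not by $G$. If $\dim H>0$, take the orthogonal projector of $\Lambda^2\R^{n-1}$ onto the Lie algebra of $H$.

If $H$ is finite, Jordan's theorem gives an abelian subgroup of index at most some $j(n)$. This subgroup preserves a line or a plane of $\R^{n-1}$, so it fixes a trace-free symmetric $2$-tensor $S\neq0$. The symmetric product of the elements of the orbit $H\cdot S$ is fixed by $H$ and has order at most $2j(n)$. If the connected group $G$ fixed this product, it would preserve the line $\R S$ by unique factorization, which is impossible.
\end{proof}

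\section{Frequency localization}\label{sec:freq}

\subsection{Spherical harmonics}

Let $\nv$ and $\nh$ be the vertical and horizontal gradients on $SM$, both valued in $\mathcal N$, and let $\Delta=\nv^*\nv$. Write $u=\sum_{k\geq0}u_k$ for the decomposition into spherical harmonics, so that $\Delta u_k=k(k+n-2)u_k$. If $u$ is smooth, the $u_k$ decay rapidly in every Sobolev norm. The \emph{degree} of $u$ is the supremum of the $k$ with $u_k\neq0$. We have $X=X_++X_-$, where $X_\pm$ shifts the degree by $\pm1$.

The magnetic flow is generated by $F=X+Y$, where $Y=(\Omega v)^\vee$. The field $Y$ generates rotations of the fibers, so it is skew-adjoint and commutes with $\Delta$. We set
\[
B=X_+-X_-,\qquad Nu_k=N_ku_k,\qquad N_k=k+\tfrac{n-2}2 .
\]
Since $\Delta-N^2$ is a constant,
\begin{equation}\label{eq:NB}
2NB=[\Delta,X]+X .
\end{equation}
Finally, recall the Riemannian commutator formulas and Pestov identity \cite{PSU15}:
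\begin{gather}
[X,\nv]=-\nh,\qquad 2\nv^*\nh=[\Delta,X]+(n-1)X,\label{eq:comm}\\
\|\nv Xu\|^2=\|X\nv u\|^2+(n-1)\|Xu\|^2-\int_{SM}\langle R(\nv u,v)v,\nv u\rangle.\label{eq:pestov}
\end{gather}
Functions are real valued, or $\R^r$-valued with componentwise conventions.

\subsection{A commutator form of the Pestov identity}

The next lemma is a rearrangement of the magnetic Pestov identity of \cite[Section 4.2]{Bea26}. We give a direct proof.

\begin{lem}\label{lem:mourre}
Let $u\in\mathcal C^\infty(SM)$, $z=\nv u$ and $h=\nh u$. Then
\[
2\langle Fu,NBu\rangle=\big\|h-\tfrac12(\Omega z)^\perp\big\|^2+\|Fu\|^2-\langle\mathcal M^\Omega z,z\rangle,
\]
where $\perp$ denotes the orthogonal projection to $\mathcal N$.
\end{lem}

\begin{proof}
Insert $X\nv u=\nv Xu-h$ in \eqref{eq:pestov} and use $2\nv^*\nh=2NB+(n-2)X$. This gives
\begin{equation}\label{eq:order0}
2\langle Xu,NBu\rangle=\|h\|^2+\|Xu\|^2-\int_{SM}\langle R(z,v)v,z\rangle .
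\end{equation}

Next, let $Z=[X,Y]$. By \eqref{eq:comm}, $Z=((\nabla_v\Omega)v)^\vee-(\Omega v)^H$, where $(\cdot)^H$ is the horizontal lift. This vector field preserves the volume. As $[\Delta,X]$ is symmetric and $[\Delta,Y]=0$,
\[
\langle Yu,[\Delta,X]u\rangle=\tfrac12\langle[\Delta,Z]u,u\rangle=\langle\nv Zu,z\rangle .
\]
Differentiating $Zu$ vertically in the direction $z$, we find pointwise
\[
\langle\nv Zu,z\rangle=\tfrac12Z|z|^2+\langle(\nabla_z\Omega)v,z\rangle-\langle\Omega z,h+(Xu)v\rangle .
\]
The first term has zero integral, and $\langle\Omega z,v\rangle=-Yu$. Hence, by \eqref{eq:NB},
\begin{equation}\label{eq:order1}
2\langle Yu,NBu\rangle=2\langle Xu,Yu\rangle+\int_{SM}\big(\langle(\nabla_z\Omega)v,z\rangle-\langle\Omega z,h\rangle\big).
\end{equation}
Equations \eqref{eq:order0} and \eqref{eq:order1} account for the terms of order $0$ and $1$ in $\Omega$ on the right side of the lemma. The terms of order $2$ cancel, because $|(\Omega z)^\perp|^2=|\Omega z|^2-(Yu)^2$ and $\langle\Omega v,z\rangle=Yu$.
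\end{proof}

The key observation is that the strength of the field in this identity may be allowed to depend on the frequency.

\begin{csq}\label{cor:signs}
Assume $\mathcal M^\Omega\leq-\kappa<0$. For a smooth function $f$, put
\[
a_k=X_+f_{k-1},\qquad b_k=X_-f_{k+1},\qquad y_k=Yf_k .
\]
Then for every sequence $(t_k)$ in $[-1,1]$,
\begin{equation}\label{eq:signs}
\kappa\|\nv f\|^2\leq\sum_k2N_k\Big(\|a_k\|^2-\|b_k\|^2+\langle y_k,\,t_ka_k-t_{k+1}b_k\rangle\Big).
\end{equation}
\end{csq}

\begin{proof}
Apply Lemma \ref{lem:mourre} to $\sum\sigma_kf_k$, where the $\sigma_k$ are arbitrary signs. This gives \eqref{eq:signs} for $t_k=\sigma_{k-1}\sigma_k$, hence for every sequence of signs. The right side is affine in $(t_k)$ with summable coefficients, so the general case follows by convexity.
\end{proof}

\subsection{Finite degree}

\begin{thm}\label{thm:degree}
Assume $\mathcal M^\Omega\leq-\kappa<0$. Let $\mathcal A\in\mathcal C^\infty(SM,\End(\R^r))$ have degree at most $1$, and let $C_0$ bound the pointwise operator norms of $\Omega$ and $\mathcal A$. There is $m_0=m_0(n,\kappa,C_0)$ such that for $m\geq m_0$ and $u\in\mathcal C^\infty(SM,\R^r)$,
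\[
\deg(F+\mathcal A)u\leq m\quad\Longrightarrow\quad\deg u\leq m-1 .
\]
\end{thm}

\begin{proof}
Choose $L\geq1$ and $0<\varepsilon\leq1/16$ such that
\begin{equation}\label{eq:constants}
C_0^2\,(432/L+32\varepsilon)<\kappa,
\end{equation}
and let $m\geq m_0:=n+L/\varepsilon$. Define $\rho_k=0$ for $k\leq m$, and
\[
\rho_k=\min\big(\varepsilon\log(k/m),\,1-L/k\big)\quad\text{for }k>m .
\]
This sequence is nondecreasing, and $\rho_{k+1}-\rho_k\leq\varepsilon/k$ for $k\geq m$. Define weights by $\chi_k=0$ for $k<m$, $\chi_m=1$, and $\chi_{k-1}=\rho_k\chi_k$ for $k>m$. They are nondecreasing and $\chi_k=O(k^L)$, so $f=\sum\chi_ku_k$ is smooth. We will show that $f=0$.

With the notation of Corollary \ref{cor:signs},
\[
\chi_{k-1}(Fu)_k=a_k+\rho_ky_k+\rho_k\rho_{k+1}b_k .
\]
Multiplying by $2/(1+\rho_k\rho_{k+1})$ and setting $d_k=a_k-b_k$, we obtain
\begin{equation}\label{eq:conj}
a_k+b_k+t_ky_k=h_k-s_kd_k,
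\end{equation}
where
\[
t_k=\frac{2\rho_k}{1+\rho_k\rho_{k+1}},\qquad s_k=\frac{1-\rho_k\rho_{k+1}}{1+\rho_k\rho_{k+1}},\qquad h_k=\frac{2\chi_{k-1}(Fu)_k}{1+\rho_k\rho_{k+1}} .
\]
Only the indices $k\geq m-1$ contribute. For these, $k\leq N_k\leq2k$ and $s_k\geq(1-\rho_k)/2\geq L/2k$. Moreover $|t_{k+1}-t_k|\leq4\varepsilon/k$. Thus
\[
s_k,t_k\in[0,1],\qquad2N_ks_k\geq L,\qquad2N_k|t_{k+1}-t_k|\leq16\varepsilon .
\]
For $k\leq m$ we have $\chi_{k-1}=0$, and for $k>m$ we have $(Fu)_k=-(\mathcal Au)_k$. Since $\mathcal A$ has degree at most $1$ and the weights are nondecreasing,
\[
\|h_k\|\leq2C_0\big(\|f_{k-1}\|+\|f_k\|+\|f_{k+1}\|\big).
\]
As $N_{j+1}\leq2j$ for $j\geq m$, this gives $\sum N_k^2\|h_k\|^2\leq144C_0^2\|\nv f\|^2$.

We now apply \eqref{eq:signs} with the above sequence $(t_k)$. By \eqref{eq:conj}, the $k$-th term of the sum equals
\[
2N_k\Big(\langle h_k,d_k\rangle-s_k\|d_k\|^2-(t_{k+1}-t_k)\langle y_k,b_k\rangle\Big).
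\]
Equation \eqref{eq:conj} also gives $\|b_k\|\leq\|h_k\|+\|d_k\|+\|y_k\|$. So this term is at most
\[
\Big(\frac{N_k}{s_k}+8\varepsilon\Big)\|h_k\|^2+(8\varepsilon-N_ks_k)\|d_k\|^2+32\varepsilon\|y_k\|^2\leq\frac{3N_k^2}L\|h_k\|^2+32\varepsilon\|y_k\|^2 .
\]
Summing over $k$ and using $\|Yf\|\leq C_0\|\nv f\|$, we get
\[
\kappa\|\nv f\|^2\leq C_0^2(432/L+32\varepsilon)\|\nv f\|^2 .
\]
By \eqref{eq:constants}, $\nv f=0$. Thus $u_k=0$ for all $k\geq m$.
\end{proof}

Although it is not needed below, we note the consequence for tensor tomography.

\begin{csq}\label{cor:tomo}
Assume $\mathcal M^\Omega<0$. If $u\in\mathcal C^\infty(SM)$ and $\deg Fu\leq m$, then $\deg u\leq\max(m-1,0)$.
\end{csq}

\begin{proof}
By Theorem \ref{thm:degree}, $u$ has finite degree $k$. If $k\geq\max(m,1)$, then $X_+u_k=(Fu)_{k+1}=0$. Inequality \eqref{eq:signs} with $f=u_k$ and all $t_j=0$ then gives $u_k=0$, a contradiction.
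\end{proof}

\subsection{Degree of invariant tensors}

In the magnetic case $\Theta$ has degree $2$, so Theorem \ref{thm:degree} does not apply directly to \eqref{eq:D}. We lower the degree by enlarging the bundle. The device is suggested by the description of magnetic geodesics as light rays of a stationary spacetime, for which see \cite{GHWW09}.

\begin{pps}\label{pps:degree}
For each $p$ there is $k$ such that, for all $\lambda\in I$, every smooth invariant section of $\mathcal N^{\otimes p}$ has degree at most $k$ as a section of the pullback of $TM^{\otimes p}$.
\end{pps}

\begin{proof}
Consider the magnetic case. Let $\mathcal E=TM\oplus\Lambda^2TM$, and put $\iota(w)=(w,v\wedge w)$ for $w\perp v$. If $w$ solves \eqref{eq:family} and $\beta=v\wedge w$, then
\[
\nabla_tw=\tfrac\lambda2\Omega w-\tfrac\lambda2\Omega(\beta)\,v,\qquad\nabla_t\beta=\lambda\,\Omega v\wedge w+\tfrac\lambda2\,v\wedge\Omega w,
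\]
where $\Omega(v\wedge w)=\langle\Omega v,w\rangle$. This is a linear system for $(w,\beta)$ whose coefficients are affine in $v$.

Hence, if $u$ is invariant, $U=\iota^{\otimes p}u$ solves $\nabla_tU=\lambda\mathcal BU$ along orbits, for an endomorphism $\mathcal B$ of $\mathcal E^{\otimes p}$ of degree at most $1$. Embed $\mathcal E^{\otimes p}$ in a trivial bundle $M\times\R^r$. The connection becomes $d+\Gamma$, for a matrix-valued $1$-form $\Gamma$ on $M$. Therefore
\[
(X+\lambda Y+\mathcal A_\lambda)U=0,\qquad\mathcal A_\lambda=\Gamma(v)-\lambda\mathcal B .
\]
Theorem \ref{thm:degree} applies to the field $\lambda\Omega$, with constants independent of $\lambda\in I$. Since $u$ is a component of $U$, this proves the claim.

In the conformal case, apply Theorem \ref{thm:degree} to the metric $g_\lambda$ and the zero field, with $\mathcal A$ the connection form of $TM^{\otimes p}$ in a fixed embedding. The constants are uniform because $I$ is compact, and rescaling frames does not change degrees.
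\end{proof}

\section{Continuation to strong fields}\label{sec:cont}

\subsection{Analytic continuation}

\begin{pps}\label{pps:cont}
Assume that $\Phi^\lambda$ fails to be ergodic for infinitely many $\lambda\in I$. Then $\Phi^\lambda$ is ergodic for no $\lambda\in I$. Moreover, there are integers $p,k$ such that for all $\lambda\in\R$ outside a discrete set, the bundle $FM\times_GW_p$ has a smooth section $u_\lambda$ of degree at most $k$ with the following properties:
\begin{itemize}
\item $D_\lambda u_\lambda=0$;
\item seen as an equivariant map $FM\to W_p$, the section $u_\lambda$ takes its values in a single $G$-orbit of unit vectors.
\end{itemize}
\end{pps}

\begin{proof}
By Theorem \ref{thm:brin} and Lemma \ref{lem:group}, there is a single $p$ such that $FM\times_GW_p\subset\mathcal N^{\otimes p}$ has a nonzero invariant section for infinitely many $\lambda\in I$. By Proposition \ref{pps:degree}, these sections have degree at most some $k$.

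Sections of $FM\times_GW_p$ of degree at most $k$ are the sections of a vector bundle $\mathcal P\to M$ of finite rank. The operator $D_\lambda$ maps them to tensor fields of degree at most $k+2$. As an operator between bundles over $M$, it has the form
\[
D_\lambda=D_0+\lambda D',
\]
where $D'$ has order zero and $D_0=X$ has order one. The principal symbol of $D_0$ at $\xi\neq0$ is multiplication by $i\xi(v)$, which is injective. So the operators $T_\lambda=D_\lambda^*D_\lambda$ are elliptic and self-adjoint, with compact resolvent and common domain $H^2$, and they are polynomial in $\lambda$.

By the Kato--Rellich theorem \cite[Chapter VII, Theorem 3.9]{Kat76}, there are real-analytic functions $\nu_j$ and $L^2$-valued real-analytic functions $\psi_j$ on $\R$ such that, for each $\lambda$, the $\psi_j(\lambda)$ form an orthonormal basis of eigenvectors of $T_\lambda$ with eigenvalues $\nu_j(\lambda)$. We have
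\[
|\nu_j'|=2|\mathrm{Re}\langle D'\psi_j,D_\lambda\psi_j\rangle|\leq2\|D'\|\sqrt{\nu_j}.
\]
If $\nu_j$ vanishes somewhere in $I$, then $\nu_j(0)\leq\|D'\|^2\max_I\lambda^2$, and this holds for only finitely many $j$. Hence one $\nu_j$ has infinitely many zeros in $I$, and vanishes identically. In particular $\ker D_\lambda\neq0$ for every $\lambda$. As $W_p$ has no nonzero $G$-fixed vector, $H_\lambda\neq G$ for every $\lambda\in I$.

Let $u_\lambda$ be the real or imaginary part of this $\psi_j(\lambda)$, chosen so as not to vanish identically. It lies in $\ker D_\lambda$ and vanishes only for a discrete set of $\lambda$. Since $u_\lambda=(1+T_\lambda)^{-l}u_\lambda$ for every $l$, it is real-analytic in $\lambda$ with values in every Sobolev space.

Let $q$ be a $G$-invariant polynomial on $W_p$. The function $q(u_\lambda)$ on $SM$ is invariant under the base flow. For $\lambda\in I$ this flow has a dense orbit, so $q(u_\lambda)$ is constant. The difference of its values at two points is analytic in $\lambda$, so $q(u_\lambda)$ is constant for every $\lambda\in\R$. Invariant polynomials separate the orbits of a compact group, hence $u_\lambda$ takes its values in one orbit. It remains to divide by the constant $|u_\lambda|$.
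\end{proof}

\subsection{The strong field limit}

Fix $x_0\in M$ and identify $T_{x_0}M$ with $\R^n$. The \emph{model at $x_0$} is the system
\begin{equation}\label{eq:model}
\dot y=v,\qquad\dot w=\Theta(x_0,v)w
\end{equation}
on the frame bundle of Euclidean space.

\begin{df}
A \emph{polynomial reduction} of the model is a smooth tensor field $u(y,v)\in(v^\perp)^{\otimes p}$ on $\R^n\times S^{n-1}$, of bounded degree in $v$ and invariant under \eqref{eq:model}, such that:
\begin{itemize}
\item the pairs $(v,u(y,v))$ lie in a single $\SO(n)$-orbit;
\item the stabilizer $K(y,v)$ of $u(y,v)$ in $\SO(v^\perp)$ is a proper subgroup.
\end{itemize}
\end{df}

\begin{pps}\label{pps:blowup}
If $\Phi^\lambda$ fails to be ergodic for infinitely many $\lambda\in I$, then the model at every point of $M$ has a polynomial reduction.
\end{pps}

\begin{proof}
Take $\lambda_j\to+\infty$ and $u_{\lambda_j}$ as in Proposition \ref{pps:cont}. Use normal coordinates $x$ centered at $x_0$, trivialize the bundles with an orthonormal frame, and set $x=y/\lambda_j$. The $u_{\lambda_j}$ become uniformly bounded functions of $y$ with values in the finite-dimensional space $\mathcal P_{x_0}$.

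In the variable $y$, the coefficients of $\lambda_j^{-1}D_{\lambda_j}$ converge in $\mathcal C^\infty_{\mathrm{loc}}$ to those of $v\cdot\partial_y+D'(x_0)$. This operator expresses invariance under \eqref{eq:model}, and its symbol is injective. By interior elliptic estimates, a subsequence of $(u_{\lambda_j})$ converges in $\mathcal C^\infty_{\mathrm{loc}}$ to an invariant field $u$ on $\R^n$.

After a further extraction, the orbits containing the values of $u_{\lambda_j}$ converge to the orbit of a unit vector of $W_p$. This vector is not fixed by $G$.
\end{proof}

\begin{rmq}\label{rmq:poly}
An equivariant map from an $\SO(n)$-orbit in a representation to another representation is the restriction of a polynomial map. Indeed, such maps form a finite-dimensional space, in which polynomial maps are dense by the Stone--Weierstrass theorem and averaging. Therefore any tensor that depends equivariantly on $(v,u(y,v))$ is again bounded, invariant, and of bounded degree in $v$.
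\end{rmq}

\section{Constant fields}\label{sec:const}

\subsection{The conformal model}

\begin{pps}\label{pps:confmodel}
If $\Theta(x_0,v)=v\wedge e$ with $e\neq0$, the model has no polynomial reduction.
\end{pps}

\begin{proof}
Rescaling $y$, we may assume $|e|=1$. Let $u$ be a polynomial reduction. Being bounded and of bounded degree, it is Lipschitz in $v$, uniformly in $y$. The orbits with $v=\pm e$ are straight lines with trivial transport, so $u(y,\pm e)$ depends only on the projection of $y$ to $e^\perp$.

For a unit vector $a\perp e$, there are orbits with
\[
v(t)=(\tanh t)\,e+(\cosh t)^{-1}a .
\]
Along such an orbit, $v$ goes from $-e$ to $e$, and the projection of $y$ to $e^\perp$ is displaced by $\pi a$. The total transport is the half-turn $r_a=r_{-a}$ in the plane spanned by $e$ and $a$. Hence $u(y+\pi a,e)=r_au(y,-e)$ for all $y$. For two unit vectors $a,a'\perp e$, it follows that
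\[
u(y+\pi a-\pi a',-e)=r_{a'}r_a\,u(y,-e).
\]
Applying this again with $(-a,-a')$ brings us back to $y$. So $(r_{a'}r_a)^2\in K(y,-e)$. This element rotates the plane of $a$ and $a'$ by four times their angle. Such rotations generate $\SO(e^\perp)$, a contradiction.
\end{proof}

\subsection{The magnetic model}

The rest of this section is devoted to the following statement.

\begin{pps}\label{pps:magmodel}
Let $\Theta(x_0,v)=\frac12(A+v\wedge Av)$, where $A$ is skew-symmetric and not resonant. Then the model has no polynomial reduction.
\end{pps}

Let $A_v=A-v\wedge Av$ be the compression of $A$ to $v^\perp$. Since $\Theta=A-\frac12A_v$, the transport over time $t$ is $e^{tA}e^{-tA_v/2}$. Invariance of $u$ thus reads
\begin{equation}\label{eq:inv}
u\Big(y+\int_0^te^{\tau A}v\,d\tau,\ e^{tA}v\Big)=e^{tA}e^{-tA_v/2}\,u(y,v).
\end{equation}
We will exploit the fact that the eigenvalues of $A_v$ vary with $v$, whereas a polynomial evaluated along $e^{tA}v$ has frequencies in a fixed countable set.

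Write $\R^n=V_1\oplus\dots\oplus V_s$, with $A^2=-b_j^2$ on $V_j$ and $0\leq b_1<\dots<b_s$. As $A$ is not resonant, $s\geq2$, and either $b_1=0$ or some ratio $b_i/b_j$ is irrational. Let $v_j$ be the components of $v$, and put
\[
S^\circ=\{v\in S^{n-1}:v_j\neq0\text{ for all }j\},\qquad C(v)=\mathrm{span}\{v_j,Av_j:1\leq j\leq s\}.
\]
On $C(v)^\perp$ we have $A_v=A$.

For $\mu>0$ distinct from the $b_j$, an eigenvector of $A_v$ with eigenvalue $i\mu$ must be a multiple of $(A-i\mu)^{-1}v$. This vector is an eigenvector exactly when it is orthogonal to $v$, that is, when
\begin{equation}\label{eq:secular}
\sum_j\frac{|v_j|^2}{b_j^2-\mu^2}=0 .
\end{equation}
The left side is strictly increasing in each gap $(b_l,b_{l+1})$. So the set $O_l$ of those $v$ for which this gap contains a root is open and contains $S^\circ$. On $O_l$, the root $\mu_l(v)$ and the corresponding real $2$-plane $\Pi_l(v)\subset C(v)\cap v^\perp$ are continuous in $v$. Counting dimensions, we get for $v\in S^\circ$ the orthogonal decomposition
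\begin{equation}\label{eq:cyclic}
C(v)=\R v\oplus\Pi_1(v)\oplus\dots\oplus\Pi_{s-1}(v)\oplus\ell(v),
\end{equation}
where $\ell(v)=\R A^{-1}v\subset\ker A_v$ if $b_1>0$, and $\ell(v)=0$ if $b_1=0$.

The $\mu_l^2$ are Jacobi's elliptic coordinates: on $S^\circ$,
\[
\sum_j\frac{|v_j|^2}{b_j^2-\tau}=\frac{\prod_l(\mu_l^2-\tau)}{\prod_j(b_j^2-\tau)} .
\]
Taking residues shows that $\mu=(\mu_1,\dots,\mu_{s-1})$ and $(|v_1|,\dots,|v_s|)$ determine each other. In particular $\mu:S^\circ\to\R^{s-1}$ is an open map. If $b_1=0$, the residue at $\tau=0$ gives
\begin{equation}\label{eq:v1}
|v_1|=\frac{\mu_1\cdots\mu_{s-1}}{b_2\cdots b_s}.
\end{equation}

\begin{lem}\label{lem:freq}
Let $u(y,v)\in(v^\perp)^{\otimes p}$ be smooth, bounded, of bounded degree in $v$, and invariant. If $s=2$ and $\dim\ker A=1$, assume in addition that $u$ is a field of orthogonal complex structures on $v^\perp$. Then $u$ does not depend on $y$, and for $v\in O_l$ the tensor $u(v)$ is fixed by all rotations of the plane $\Pi_l(v)$.
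\end{lem}

\begin{proof}
Let $\Xi$ be the set of $\xi\in\R^n$ for which there is a nonzero complex tensor field $z(v)\in(v^\perp)_\C^{\otimes p}$, of degree at most that of $u$, such that $e^{i\langle\xi,y\rangle}z(v)$ is invariant. Invariance is a linear system in $y$ with constant coefficients, and its full symbol is injective outside $\Xi$. So the Fourier transform of $u$ in $y$ is supported in $\Xi$.

Fix such a pair $(\xi,z)$, and $v$ with $z(v)\neq0$. By \eqref{eq:inv},
\begin{equation}\label{eq:mode}
e^{i\psi(t)}e^{-tA}z(e^{tA}v)=e^{-tA_v/2}z(v),\qquad\psi(t)=\int_0^t\langle\xi,e^{\tau A}v\rangle\,d\tau .
\end{equation}
The entire function $e^{i\psi}$ is thus a quotient of entire functions of exponential type. It has order at most $1$, so $\psi$ is affine by Hadamard's theorem, and $\langle\xi,Av\rangle=\psi''(0)=0$. This holds for a dense set of $v$. Therefore $A\xi=0$ and $\psi(t)=t\langle\xi,v\rangle$.

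For $v\in S^\circ$, orient the planes $\Pi_l(v)$ by $A_v$. Decompose $z(v)=\sum z_{\mathbf m}(v)$ into weight vectors for the rotations of these planes, with $\mathbf m\in\Z^{s-1}$ and $|m_l|\leq p$. The $z_{\mathbf m}$ are continuous on $S^\circ$. By \eqref{eq:cyclic},
\[
e^{-tA_v/2}z_{\mathbf m}(v)=e^{-it\,\mathbf m\cdot\mu(v)/2}\,e^{-tA'/2}z_{\mathbf m}(v),
\]
where $A'$ equals $A$ on $C(v)^\perp$ and $0$ on $C(v)$. Compare the frequencies in the component of weight $\mathbf m$ of \eqref{eq:mode}. We find that the function
\begin{equation}\label{eq:phase}
\langle\xi,v\rangle+\tfrac12\,\mathbf m\cdot\mu(v)
\end{equation}
takes its values in the countable set $\frac12\sum_j\Z b_j$ wherever $z_{\mathbf m}\neq0$. It is therefore locally constant on that open set. Fix $\mathbf m$ with $z_{\mathbf m}\not\equiv0$. There are three cases.

If $\dim\ker A\neq1$, then $\xi=0$. This is clear if $A$ is invertible. Otherwise we can rotate $v_1$ inside $V_1=\ker A$ without changing $\mu$. Since $\mu$ is open, we then get $\mathbf m=0$.

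If $\dim\ker A=1$, then by \eqref{eq:v1} we have locally $\langle\xi,v\rangle=c\,\mu_1\cdots\mu_{s-1}$, with $|c|=|\xi|/(b_2\cdots b_s)$. For $s\geq3$, constancy of \eqref{eq:phase} again forces $\xi=0$ and $\mathbf m=0$. In these two cases $\Xi\subset\{0\}$. A bounded function with spectrum in $\{0\}$ is constant, so the lemma follows on $S^\circ$, and on $O_l$ by continuity.

Finally, let $\dim\ker A=1$ and $s=2$. Then $c=-m_1/2$. Hence $|\xi|=|m_1|b_2/2$, and \eqref{eq:phase} vanishes wherever $z_{\mathbf m}\neq0$. In particular $\Xi$ is finite, and $u$ is a finite sum of invariant fields $e^{i\langle\xi,y\rangle}z_\xi(v)$. Take $t=2\pi/b_2$ in \eqref{eq:mode}. We see that each $z_\xi(v)$ is fixed by the involution equal to $1$ on $C(v)$ and $-1$ on $C(v)^\perp$. So the complex structure $u(y,v)$ preserves the plane $\Pi_1(v)=C(v)\cap v^\perp$, and hence commutes with its rotations. Thus only the weight $m_1=0$ occurs, and then only $\xi=0$.
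\end{proof}

We will restrict to the following great circles. Let $i<j$, with $i=1$ if $A$ is singular. Choose unit vectors $a\in V_i$ and $w\in V_j$, and put
\begin{equation}\label{eq:circle}
v_\theta=\cos\theta\,a+\sin\theta\,w,\qquad C=\mathrm{span}(a,Aa,w,Aw).
\end{equation}
Let $\Pi_\theta$ be the orthogonal complement of $\R v_\theta\oplus\ell(v_\theta)$ in $C$. This plane depends continuously on $\theta$. By \eqref{eq:secular}, $A_{v_\theta}$ rotates it with frequency $\mu$, where
\[
\mu^2=b_i^2\sin^2\theta+b_j^2\cos^2\theta .
\]
So $\Pi_\theta=\Pi_l(v_\theta)$ whenever $\mu\in(b_l,b_{l+1})$. This covers all but finitely many $\theta\in[0,\pi]$.

\subsection{Even dimensions}

We need an elementary fact about plane rotations.

\begin{lem}\label{lem:plane}
Let $d$ be odd. If a subalgebra $\frk k\subset\frk{so}(d)$ acts irreducibly and contains $e_1\wedge e_2$, then $\frk k=\frk{so}(d)$.
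\end{lem}

\begin{proof}
Let $\Pi=\mathrm{span}(e_1,e_2)$ and $\epsilon=e_1+ie_2$. Decomposing under $\mathrm{ad}(e_1\wedge e_2)$ gives
\[
\frk k_\C=\frk k_0\oplus(\epsilon\wedge L)\oplus(\bar\epsilon\wedge\bar L),\qquad L\subset\Pi^\perp_\C,
\]
where $\frk k_0$ preserves $\Pi_\C$, $L$ and $\bar L$. The space $\Pi_\C\oplus(L+\bar L)$ is invariant, so $L+\bar L=\Pi_\C^\perp$. This space has odd dimension, hence $L\cap\bar L$ contains a real unit vector $e_3$.

For $z\in L$, the bracket $[\epsilon\wedge z,\bar\epsilon\wedge e_3]$ equals $2z\wedge e_3$ modulo $e_1\wedge e_2$. It follows that $\frk k$ contains $e_3\wedge\R^d$, which generates $\frk{so}(d)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pps:magmodel} for $n$ even]
Let $u$ be a polynomial reduction. All the $V_j$ have even dimension. Hence Lemma \ref{lem:freq} applies, and $S^\circ$ and the $O_l$ are connected. The group $K(v)$ does not depend on $y$, and its identity component $K^0(v)$ contains the rotations of $\Pi_l(v)$. Note that a subspace invariant under these rotations either contains $\Pi_l(v)$ or is orthogonal to it. By Lemma \ref{lem:plane}, $K^0(v)$ acts reducibly on $v^\perp$.

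Fix $v^*\in S^\circ$. The smallest $K^0(v^*)$-invariant subspace containing $\Pi_1(v^*)$ is therefore proper. The field $u$ reduces the structure group of $TS^{n-1}$ to $K$. Since the sphere is simply connected, each component of this reduction is a reduction to $K^0$, and it is preserved by the transport. So our subspace extends to an invariant subbundle $E\subset TS^{n-1}$, with $K^0(v)$-invariant fibers. Its orthogonal complement $E'$ is nonzero.

\smallskip
\emph{Step 1: all the planes $\Pi_l$ lie in $E$.} By connectedness of $O_l$, each $\Pi_l$ lies everywhere in $E$ or everywhere in $E'$. Take $(i,j)=(1,s)$ in \eqref{eq:circle}. As $\theta$ runs over $(0,\pi/2)$, the continuous family $\Pi_\theta$ coincides successively with each $\Pi_l$. As $\Pi_1\subset E$, the claim follows.

By \eqref{eq:cyclic}, since $v_j\perp\ell(v)$, we deduce that $E'(v)\perp v_j$ for $v\in S^\circ$. If $v_j=0$, we can approximate $v$ by points of $S^\circ$ whose component in $V_j$ has any prescribed direction. Hence
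\begin{equation}\label{eq:perp}
E'(v)\perp V_j\quad\text{whenever }v_j=0 .
\end{equation}

\emph{Step 2: restriction to a circle.} If $A$ is singular, take $(i,j)=(1,2)$ in \eqref{eq:circle}. Otherwise take $i<j$ with $b_i/b_j$ irrational. Put $V_i'=V_i\cap C^\perp$ and $V_j'=V_j\cap C^\perp$. By Step 1 and \eqref{eq:perp},
\[
E'(v_\theta)\subset V_i'\oplus V_j'\oplus\ell(v_\theta).
\]
The transport acts by $e^{tA/2}$ on $V_i'\oplus V_j'$ and by $e^{tA}$ on $\ell(v_\theta)$.

In both cases there are times $t$ for which $(tb_i,tb_j)$ tends to $(0,2\pi)$ modulo $4\pi$. In the limit, $E'(v_\theta)$ is preserved by the involution equal to $-1$ on $V_j'$ and to $1$ on its orthogonal complement. So the orthogonal projectors onto $E'(v_\theta)$ and onto $V_j'$ commute. Their product is a projector depending continuously on $\theta$, and it vanishes at $\theta=0$ by \eqref{eq:perp}. Therefore $E'(v_\theta)\perp V_j'$ for all $\theta$.

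\smallskip
\emph{Step 3: conclusion.} If $A$ is singular, we now have $E'(v_\theta)\subset V_1$. At $\theta=\pi/2$, \eqref{eq:perp} gives $E'=0$, a contradiction.

If $b_i/b_j$ is irrational, exchanging the roles of $i$ and $j$ also gives $E'(v_\theta)\perp V_i'$. Thus $E'(v_\theta)=\R A^{-1}v_\theta$. In particular $E'$ is a line, so its vectors are fixed by $K^0$. By minimality of $E$, every vector fixed by $K^0$ lies in $E'$. Hence $E'$ is the fixed space of $K^0$, and its projector $P$ is an equivariant function of $(v,u)$. By Remark \ref{rmq:poly}, $P(v_\theta)$ is a trigonometric polynomial in $\theta$. However, for the unit vector $e=Aa/b_i$,
\[
\langle P(v_\theta)e,e\rangle=\frac{b_j^2\cos^2\theta}{b_j^2\cos^2\theta+b_i^2\sin^2\theta},
\]
and this function has complex poles because $b_i\neq b_j$.
\end{proof}

\subsection{Dimension seven}

\begin{proof}[Proof of Proposition \ref{pps:magmodel} for $n=7$]
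Here $b_1=0$. Let $u$ be a polynomial reduction. The bundle $TS^6$ has no proper nonzero subbundle, since its Euler class is nonzero. So $K^0$ acts irreducibly on $\R^6$. The only connected subgroup of $\SO(6)$ acting irreducibly on $\C^6$ is $\SO(6)$ itself. Hence $K^0$ commutes with an orthogonal complex structure, unique up to sign, and the orientation fixes the sign (compare \cite[Theorem 3.8]{CLMS24}).

By Remark \ref{rmq:poly} and Lemma \ref{lem:freq}, we obtain an invariant complex structure $J(v)$ on $TS^6$, independent of $y$, which preserves the planes $\Pi_l(v)$.

Consider the circles \eqref{eq:circle} with $i=1$, a fixed $a$, and $\theta\in[0,\pi]$. By continuity, $J(v_\theta)$ preserves $\Pi_\theta=\mathrm{span}(\partial_\theta v_\theta,Aw)$ for all $\theta$. Thus it also preserves $C^\perp$, and
\begin{equation}\label{eq:J}
J(v_\theta)\,\partial_\theta v_\theta=\epsilon_jAw/b_j,
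\end{equation}
where the sign $\epsilon_j$ is independent of $\theta$ and of the unit vector $w\in V_j$. Taking $\theta=0$ and $\theta=\pi$ gives
\begin{equation}\label{eq:flip}
J(\pm a)=\pm\epsilon_jA/b_j\quad\text{on }V_j,\qquad j\geq2 .
\end{equation}
We show that this change of sign is impossible.

Suppose $s\geq3$, and take $w\in V_s$. After time $2\pi/b_s$, the vector $v_\theta$ returns to itself, and the transport on $C^\perp$ is $T=e^{\pi A/b_s}$. So $J(v_\theta)$ commutes with $T$ on $C^\perp$. Now $V_2$ is an eigenspace of $T+T^{-1}$, on which $T-T^{-1}$ is a nonzero multiple of $A$. Hence $J(v_\theta)$ preserves $V_2$ and commutes with $A$ there. Then $J(v_\theta)A/b_2$ is a continuous family of involutions of $V_2$. By \eqref{eq:flip} it joins $\id$ to $-\id$, which is absurd.

Suppose $s=2$. At $\theta=\pi/2$, \eqref{eq:J} shows that $J(w)a$ is parallel to $Aw$. This holds for every $a\in V_1$, so $\dim V_1=1$. After rescaling, $V_2=\C^3$ and $A$ is multiplication by $i$.

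Let $Q\to S^5$ be the bundle whose fiber at $w$ is the Hermitian orthogonal complement of $w$ in $\C^3$. This fiber is $C^\perp$, so $J(v_\theta)$ defines a continuous family of complex structures $J_\theta$ on $Q$. By \eqref{eq:inv}, they are invariant under
\[
(w,z)\mapsto(e^{it}w,e^{it/2}z).
\]
At $t=2\pi$ this map acts trivially on the determinant of $(Q,J_\theta)$, which therefore descends to a line bundle $L_\theta$ on $\mathbb P^2(\C)$.

For the standard complex structure of $Q$, the determinant is trivialized by $\det(w,\cdot,\cdot)$, and the action has weight $2$ in this trivialization. So $L_0$ has degree $\pm2$. By \eqref{eq:flip}, $L_\pi$ is the conjugate of $L_0$ and has the opposite degree. This contradicts the continuity of the family $(L_\theta)$.
\end{proof}

\section{Frame flow ergodicity}\label{sec:proofs}

Recall that if $n\neq7$ is odd, $\Phi^\lambda$ is ergodic for all $\lambda\in I$, so there is nothing to prove. We keep the assumption that $n$ is even or $n=7$.

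\begin{proof}[Proof of Theorem \ref{thm:conformal}]
Choose $x_0$ with $\nabla\phi(x_0)\neq0$. If infinitely many $\lambda\in I$ were non-ergodic, Proposition \ref{pps:blowup} would give a polynomial reduction of the model at $x_0$. This contradicts Proposition \ref{pps:confmodel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Assume that (1) fails. By Proposition \ref{pps:cont}, no $\lambda\in[-1,1]$ is ergodic. By Proposition \ref{pps:blowup}, the model at every point $x$ has a polynomial reduction. By Proposition \ref{pps:magmodel}, $\Omega_x$ is then resonant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
By Theorem \ref{thm:closed}, it suffices to show that a nonzero exact form $\Omega=d\alpha$ is not resonant. Suppose it is. Then $\Omega$ is nondegenerate wherever it is nonzero, so $n=2m$ with $m\geq2$. Let $U$ be a connected component of $\{\Omega\neq0\}$. The form $\Omega^m$ is nowhere zero on $U$, hence $\int_U\Omega^m\neq0$.

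Let $\eta$ be a smooth function on $\R$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The function $\eta_\delta=\eta(|\Omega|/\delta)$ on $U$ is smooth with compact support, and $|d\eta_\delta|\leq C/\delta$. By Stokes' theorem,
\[
\Big|\int_U\eta_\delta\,\Omega^m\Big|=\Big|\int_Ud\eta_\delta\wedge\alpha\wedge\Omega^{m-1}\Big|\leq C\delta^{m-2}\,\mathrm{vol}\{\delta\leq|\Omega|\leq2\delta\}.
\]
The right side tends to $0$ with $\delta$, so $\int_U\Omega^m=0$, a contradiction.

For the last assertion, choose $\lambda_0>0$ with $\mathcal M^{\lambda_0\Omega}<0$ and apply the first one to $\lambda_0\Omega$. As the exceptions are finite in number, $\Phi^{\lambda\Omega}$ is ergodic for all small $\lambda>0$.
\end{proof}

\begin{rmq}
In Theorem \ref{thm:closed}, closedness of $\Omega$ was used only to ensure that the magnetic flows are Anosov for $\lambda\in[-1,1]$. The Anosov property is open. So if $g$ is negatively curved and $\Omega$ is any non-resonant $2$-form, closed or not, the magnetic frame flow is ergodic at all sufficiently high energies.
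\end{rmq}

\end{document}
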